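\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\lib}{\mathbb L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cB}{\mathcal B}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fu}{\mathfrak u}
\newcommand{\sN}{\mathsf N}
\newcommand{\sP}{\mathsf P}
\newcommand{\hq}{/\!\!/}
\newcommand{\Lie}{\mathcal L ie}
\DeclareMathOperator{\aut}{aut}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Hom}{Hom}
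\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\MC}{MC}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{Stable cohomology of classifying spaces of fibrations\\ whose fiber is a manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a simply connected closed manifold of dimension $2n\ge4$ and let $f\colon M\to B$ be an $n$-connected map. Oriented fibrations with fiber $M$, with a map from the total space to $B$ extending $f$, are classified by a space $\cM(f)$. We determine the ring $H^*(\cM(f);\Q)$ in a range of degrees which tends to infinity with the genus of $f$. It is free graded commutative, on the Borel classes of an arithmetic group and on the positive degree cohomology of a complex of Lie graphs whose hairs are decorated by a Lie model of $B$. For a Postnikov section $B$ of $M$, this gives the cohomology of the fiber of $B\aut(M)\to B\aut(B)$. Among the consequences we obtain the stable ring of characteristic classes of oriented fibrations whose fiber is a simply connected $4$-manifold, an $(n-1)$-connected $2n$-manifold, or a complete intersection of odd complex dimension at least $3$.
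\end{abstract}

\section*{Introduction}

By the classification theorems of Stasheff and May \cite{sta,may}, the cohomology of $B\aut(X)$ is the ring of characteristic classes of fibrations with fiber $X$. Computing this ring is a principal aim of the algebraic models of $B\aut(X)$. For a simply connected finite complex $X$ such models are now available. Sullivan and Tanr\'e \cite{sul,tan} describe the universal cover by a differential graded Lie algebra (dgl) of derivations. F\'elix, Fuentes and Murillo \cite{ffm} do the same for the covers associated to groups which act nilpotently on homology. Berglund and Zeman \cite{bz} model the whole space by such a dgl together with an action of an arithmetic group. However, these dgl's are usually infinite dimensional and their differentials encode the entire rational homotopy type of $X$, so the models do not by themselves tell what the ring is.

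For smooth bundles the corresponding problem has been solved in a stable range, by Madsen and Weiss for surfaces \cite{mw} and by Galatius and Randal-Williams for manifolds of higher even dimension \cite{grw1,grw2}. The closest results for fibrations concern particular manifolds. Berglund and Madsen \cite{bm} computed the stable cohomology for the self equivalences, relative to the boundary, of $\#^g(S^n\times S^n)$ with a disc removed. Stoll \cite{stoll}, using a stability theorem of Grey \cite{grey}, treated punctured connected sums of copies of $S^k\times S^l$ for suitable $k<l$. In these cases the manifold is homotopy equivalent to a wedge of spheres and the dgl of derivations has zero differential. In this paper we treat all simply connected closed manifolds of even dimension.

Throughout, $M$ is a simply connected closed oriented manifold of dimension $2n\ge4$, and $\aut^+(M)$ is its monoid of orientation preserving self homotopy equivalences. We fix a simply connected complex $B$ of finite type and an $n$-connected map $f\colon M\to B$, that is, $\pi_i(f)$ is bijective for $i<n$ and surjective for $i=n$. Let
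$$
\cM(f)\subset\map(M,B)\hq\aut^+(M)
$$
be the component of $f$ in the Borel construction. It classifies oriented fibrations with fiber $M$, endowed with a map from the total space to $B$ which is equivalent to $f$ on each fiber. Let $K$ be the kernel of $H_n(f;\Q)$. The {\em genus} of $f$ is the largest $g$ for which $K$, with the intersection form, contains an orthogonal sum of $g$ hyperbolic planes.

Let $\fb$ be a Lie model of $B$. In \S\ref{graphs} we define a cochain complex $\cG(B)=\bigoplus_{r\ge0}\cG_r(B)$, which depends only on $\fb$ and $n$. It is spanned by connected graphs with first Betti number $r$, whose internal vertices are decorated by the dual of the cyclic Lie operad and whose hairs are decorated by the dual of $\fb$. Finally, let $\cB_n$ be the polynomial algebra on one generator in each degree $4,8,12,\dots$ if $n$ is even, and in each degree $2,6,10,\dots$ if $n$ is odd. We prove:

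\begin{theorem}\label{main}
For every $k$ there is an integer $g_0(k)$, independent of $M$, $B$ and $n$, with the following property. If $f$ has genus at least $g_0(k)$, there is a morphism of graded algebras
$$
\cB_n\otimes\Lambda H^{>0}\bigl(\cG(B)\bigr)\longrightarrow H^*(\cM(f);\Q)
$$
which is an isomorphism in degrees $\le k$.
\end{theorem}

Here $\Lambda$ denotes the free graded commutative algebra. Observe that the left hand side does not involve $M$ or $f$. To describe the generators, let $\Gamma_{r,h}$ be the group of homotopy classes of self equivalences of a connected graph of rank $r$, relative to $h$ leaves. Thus $\Gamma_{r,0}=\Out(F_r)$ and $\Gamma_{0,h}$ is trivial.

\begin{proposition}\label{generators}
{\rm(i)} $H^i(\cG_0(B))\cong\widetilde H^{i+2n}(B;\Q)$ for all $i$.

{\rm(ii)} If $B$ is rationally an H-space and $\pi=\Hom(\pi_*B,\Q)$, then
$$
H\bigl(\cG(B)\bigr)\cong\bigoplus_{(r,h)\ne(0,0),(1,0)}H_*(\Gamma_{r,h};\Q)\otimes_{\Sigma_h}\pi^{\otimes h},
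$$
where $H_j(\Gamma_{r,h};\Q)\otimes(\pi^{\otimes h})^q$ contributes in degree $2n(r-1)+q-j$.
\end{proposition}

By (i), the trees provide generators indexed in the same way as the Miller--Morita--Mumford classes of the smooth theory. The space $B\aut^+(M)$ is reached by a canonical choice of $B$.

\begin{corollary}\label{postnikov}
Let $f\colon M\to B$ be the $(n-1)$st Postnikov section of $M$. Let $I$ be the image of $\pi_0\aut^+(M)\to\pi_0\aut(B)$, and $\aut_I(B)$ the union of the components in $I$. There is a fibration sequence
$$
\cM(f)\longrightarrow B\aut^+(M)\longrightarrow B\aut_I(B).
$$
If $f$ has genus at least $g_0(k)$, for instance if $M$ has that many connected summands $S^n\times S^n$, the cohomology of the fiber is $\cB_n\otimes\Lambda H^{>0}(\cG(B))$ in degrees $\le k$.
\end{corollary}

The general smooth theorem in \cite{grw2} has the same shape. We do not compute the Serre spectral sequence of this fibration in general, but in the following cases we get the whole ring.

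\begin{corollary}\label{highly}
Let $M$ be $(n-1)$-connected, for instance any simply connected $4$-manifold, and assume that its rational intersection form has Witt index at least $g_0(k)$. Then, in degrees $\le k$,
$$
H^*(B\aut^+(M);\Q)\cong\cB_n\otimes\Lambda\Bigl(\bigoplus_{r\ge2,\ j\ge0}H_j(\Out(F_r);\Q)\Bigr),
$$
with $H_j(\Out(F_r);\Q)$ in degree $2n(r-1)-j$.
\end{corollary}

This is the ring found in \cite{bm} for the punctured manifolds. To our knowledge the statement for closed manifolds is new even for $\#^g(S^n\times S^n)$.

\begin{corollary}\label{complete}
Let $M$ be a smooth projective complete intersection of odd complex dimension $n\ge3$ with $b_n(M)\ge2g_0(k)$. Then, in degrees $\le k$, $H^*(B\aut^+(M);\Q)$ is the tensor product of $\cB_n$ and the free graded commutative algebra on the coinvariants $H_j(\Gamma_{r,h};\Q)_{\Sigma_h}$, placed in degree $2n(r-1)+2h-j$. Here $h\ge n+2$ if $r=0$, $h\ge1$ if $r=1$, and $h\ge0$ if $r\ge2$.
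\end{corollary}

Several of our tools are taken from earlier work. The passage from invariants to graphs, and the classes obtained by contracting structure tensors along graphs, are due to Kontsevich \cite{ko1,ko2}. Berglund \cite{ber3} has constructed classes of this kind for Poincar\'e duality fibrations. Hairy Lie graphs were introduced by Conant, Kassabov and Vogtmann \cite{ckv}. The separation of an arithmetic and a nilpotent part, followed by Borel's vanishing theorem, is the method of \cite{bm,bz}; see \cite{bs} for relative and bundle versions of the models.

The new step is the computation of the invariant part of the model for an arbitrary pair $(M,f)$. It is described by graphs which carry additional labels in the homology of $M$. The truncation of the model to non-negative degrees makes these graphs hard to handle. We show that the connectivity of $f$ allows one to undo the truncation, and that afterwards all the labeled graphs cancel. The cancellation is by bivalent vertices, a familiar device for graph complexes; see \cite{fnw} for other stable computations with decorated graphs.

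In \S\ref{prelim} we recall the Lie models that we need and adapt the dgl of derivations of \cite{ffm} to Poincar\'e duality. Section \ref{graphs} introduces the graph complex. In \S\ref{model} we construct an equivariant model of a cover of $\cM(f)$ (Proposition \ref{comparison}), and in \S\ref{invariants} we compute its invariants (Theorem \ref{algebraic}). Theorem \ref{main} is proved in \S\ref{proof}, and the remaining statements in \S\ref{apli}.

\section{Lie models of manifolds and their self equivalences}\label{prelim}

The ground field is $\Q$. Lie algebras are graded homologically, and commutative differential graded algebras (cdga's) cohomologically. We write $\lib(U)$ for the free Lie algebra on $U$, $U^\sharp$ for the graded dual, and $\Omega_\bullet$ for the polynomial forms on simplices. The realization of a dgl or $L_\infty$-algebra $\mathfrak g$ is the simplicial set of Maurer--Cartan elements $\langle\mathfrak g\rangle=\MC(\Omega_\bullet\otimes\mathfrak g)$.

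Suppose that $\mathfrak g$ is of finite type, bounded below and degreewise nilpotent, and let $z\in\MC(\mathfrak g)$. Perturb $\mathfrak g$ by $z$ and keep the elements of positive degree and the cycles of degree $0$. The resulting $L_\infty$-algebra $\mathfrak g^z$ is the {\em component} of $\mathfrak g$ at $z$. By \cite{ber1}, the natural map $\langle\mathfrak g^z\rangle\to\langle\mathfrak g\rangle$ is an equivalence onto the component of $z$. Moreover, $\langle\mathfrak g^z\rangle$ is a nilpotent rational space, and the natural map from the cochain algebra of $\mathfrak g^z$ to the polynomial forms on $\langle\mathfrak g^z\rangle$ is a quasi-isomorphism.

A {\em form space} is a finite dimensional graded vector space $U$ with a non-degenerate element $\omega_U\in\lib^2(U)$ of degree $2n-2$. Its inverse is a graded antisymmetric form on $U$. Let $\Lie((m))$ be the component with $m$ legs of the cyclic Lie operad, and put
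$$
\cT(U)=\bigoplus_{m\ge2}\bigl(\Lie((m))\otimes U^{\otimes m}\bigr)_{\Sigma_m}.
$$
This is spanned by unrooted Lie trees with leaves in $U$. A tree $S$ defines a derivation $\theta_S$ of $\lib(U)$: to get $\theta_S(x)$, pair $x$ with a leaf, read the tree as a bracket rooted at that leaf, and sum over the leaves. The map $S\mapsto\theta_S$ is an isomorphism, of degree $2-2n$, onto the derivations which annihilate $\omega_U$. The commutator corresponds to the bracket $\{\ ,\ \}$ which glues two trees along a pair of leaves \cite{ko1,bm}. Since the characteristic is zero, a basis element $v$ does not occur in $S$ if and only if $\theta_S$ vanishes on the element dual to $v$ under the form.

By a theorem of Stasheff \cite{sta2}, see also \cite[\S3]{bm}, the minimal Lie model of $M$ can be written
$$
L=(\lib(V\oplus\Q\gamma),d),\qquad d\gamma=\omega_V,\qquad dV\subset\lib^{\ge2}(V).
$$
Here $V_j=H_{j+1}(M;\Q)$ for $1\le j\le2n-3$, the element $\omega_V$ is dual to the intersection form, and $|\gamma|=2n-1$. To deal with free homotopies we adjoin a Maurer--Cartan element $u$ of degree $-1$:
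$$
L_+=(\lib(U),d_+),\qquad U=\Q u\oplus V\oplus\Q\gamma,\qquad d_+u=-\tfrac12[u,u],\qquad d_+x=dx-[u,x]\quad(x\in L).
$$
Then $U$ is a form space with $\omega_U=d_+\gamma=\omega_V-[u,\gamma]$, and $d_+\omega_U=0$.

Let $\fd$ be the dgl of derivations of $L_+$ which map $U$ into $L$. This is the twisted product $\Der L\,\widetilde\times\,sL$ of \cite{tan,ffm}. Given a unipotent algebraic group $\sN$ of graded automorphisms of $H_*(M;\Q)$, let $\fd^\sN\subset\fd$ consist of the elements of positive degree and of the $0$-cycles whose linear part lies in the Lie algebra of $\sN$. Write $\aut_\sN$ for the self equivalences which act on rational homology through $\sN$. The simplicial group $\exp Z_0(\Omega_\bullet\otimes\fd^\sN)$ acts on $\Omega_\bullet\otimes L_+$, and hence on $u+\langle L\rangle\cong\langle L\rangle\simeq M_\Q$. We use the following known results.

\begin{theorem}\label{known}
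{\rm(i) \cite{ber1,bfmt}} Let $\fb$ be a positively graded dgl of finite type, and let $F_\bullet$ be the simplicial set of dgl morphisms $L_+\to\Omega_\bullet\otimes\fb$. Evaluation on $u+\langle L\rangle$ is a weak equivalence $F_\bullet\to\map(\langle L\rangle,\langle\fb\rangle)$.

{\rm(ii) \cite{ber2,ffm,bz}} The above action is a weak equivalence $\exp Z_0(\Omega_\bullet\otimes\fd^\sN)\to\aut_\sN\langle L\rangle$.
\end{theorem}

Consider now the sub dgl
$$
\fa=\{\theta\in\Der L_+:\ \theta\gamma=0,\ \theta\omega_U=0\}.
$$
It corresponds to the trees in which $u$ does not occur, so $\fa\cong\cT(V\oplus\Q\gamma)$ and $\fa\subset\fd$. Inner derivations act trivially on unrooted trees. Therefore the differential of $\fa$ is given by applying the differential $d$ of $L$ to the leaves. The next lemma is a variant of the comparison between cyclic and ordinary $C_\infty$-structures in \cite{hl}.

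\begin{lemma}\label{cyclic}
The inclusion of $\fu=\fa\cap\fd^\sN$ in $\fd^\sN$ is a quasi-isomorphism. Hence $\cU=\exp Z_0(\Omega_\bullet\otimes\fu)\to\aut_\sN\langle L\rangle$ is a weak equivalence.
\end{lemma}

\begin{proof}
The elements $\gamma$ and $\omega_U$ span an acyclic subcomplex of $L_+$. Restricting to it and setting $u=0$ gives a chain map from $\fd$ to the acyclic complex $\Hom(\Q\gamma\oplus\Q\omega_U,L)$, with kernel $\fa$. The value on $\omega_U$ is $\theta\omega_V-[\theta u,\gamma]$, which ranges over all decomposable elements of $L$, independently of $\theta\gamma$. So the cokernel is $\Hom(\Q\omega_U,V\oplus\Q\gamma)$. It lies in negative degrees, except for one line in degree $1$.

It follows that the image has no homology in positive degrees, and that its $H_0$ is a line, detected by the coefficient of $\gamma$ in $\theta\gamma$. Thus $H_j(\fa)=H_j(\fd)$ for $j\ge1$, and $H_0(\fa)$ is the subspace of $H_0(\fd)$ on which this coefficient vanishes. It vanishes on $\fd^\sN$ because $\sN$ is unipotent. As boundaries have zero linear part, the first assertion follows. The second holds because the homotopy groups of $Z_0(\Omega_\bullet\otimes\fu)$ are $H_*(\fu)$, and likewise for $\fd^\sN$.
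\end{proof}

\section{Graph complexes}\label{graphs}

In this section $\fb$ is a positively graded dgl of finite type, and cdga's are $\Z$-graded. For $\beta\in(\fb_j)^\sharp$ we write $|\beta|=j$.

\begin{definition}
A {\em structure} on a form space $U$ over a cdga $R$ consists of a differential $d_R+\theta_S$ on $R\otimes\lib(U)$ with $S\in R\otimes\cT(U)$, an $R$-linear dgl morphism $\Phi\colon R\otimes\lib(U)\to R\otimes\fb$, and an element $\tau\in R\otimes\fb$ whose boundary is $\Phi(\omega_U)$.
\end{definition}

Tensor products are completed here, so that arbitrary families of coefficients are allowed. The conditions read
\begin{equation}\label{equations}
d_RS=-\tfrac12\{S,S\},\qquad d_R\Phi=\Phi\,\theta_S-d_\fb\Phi,\qquad d_R\tau=\Phi(\omega_U)-d_\fb\tau .
\end{equation}
Identify $U^\sharp$ with $U$ by means of the form. A structure is then a family of tensors
$$
S_\lambda\in R\otimes U^{\otimes m},\qquad\Phi_\beta\in R\otimes U,\qquad\tau_\beta\in R\qquad\bigl(\lambda\in\Lie((m))^\sharp,\ \beta\in\fb^\sharp\bigr),
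$$
of total cohomological degrees $3-2n$, $|\beta|+2-2n$ and $|\beta|+1-2n$. We draw them as an {\em internal vertex} with $m\ge2$ legs, a {\em hair} with one leg, and a {\em point} with no legs. Equations (\ref{equations}) express the differential of each tensor as a finite sum of contractions, which we call the {\em expansions} of the vertex:
\begin{itemize}
\item an internal vertex splits into two internal vertices joined by an edge;
\item a hair $\beta$ becomes the hair $d_\fb^\sharp\beta$, or an internal vertex carrying $j\ge1$ hairs, decorated by means of the dual of the structure map $\Lie(j)\otimes\fb^{\otimes j}\to\fb$;
\item a point $\beta$ becomes the point $d_\fb^\sharp\beta$, or two hairs joined by an edge, decorated by means of the dual of the bracket.
\end{itemize}
For a given $U$ there is a universal structure. Its algebra $R$ is free on the coordinates of these tensors, with the differential (\ref{equations}).

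A {\em graph} is a finite set of vertices with a perfect matching of their legs. To a graph we associate the tensor product of the spaces of decorations of its vertices, in the above degrees, and of one line for each edge. This line has degree $2n-2$, and reversing the edge acts on it by $-1$. We then take coinvariants under the automorphisms of the graph, with the Koszul rule. This fixes all signs, and is what we mean by the span of a class of decorated graphs. Given a structure over $R$, contraction along the edges assigns to each decorated graph $\Xi$ an element $Z(\Xi)\in R$ of the same degree.

We use classical invariant theory \cite{weyl} in the following form. Let $H$ be a form space concentrated in degree $n-1$, and let $G$ be its isometry group, which is orthogonal for $n$ even and symplectic for $n$ odd. Let $E=\bigoplus_m(E(m)\otimes (H^\sharp)^{\otimes m})_{\Sigma_m}$.
\begin{itemize}
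\item[(IT)] Contraction maps the span of all graphs with $m$-valent vertices decorated by $E(m)$ onto $(\Lambda E)^G$. It is injective on the span of the graphs with at most $\frac12\dim H$ edges.
\end{itemize}
Applying this to the universal structure on a large $H$, we see that the sum of all expansions of all vertices is a differential on the span of the graphs. By (\ref{equations}), $Z$ is a chain map for every structure on every form space.

\begin{definition}
$\cG(\fb)$ is the span of the non-empty connected graphs all of whose internal vertices have at least three legs. Its part of {\em rank}, or first Betti number, $r$ is $\cG_r(\fb)$. If $\fb$ is a Lie model of $B$ we write $\cG(B)$.
\end{definition}

Each $\cG_r(\fb)$ is a subcomplex. Indeed, the expansions which create a bivalent vertex add up to the action of the linear part of $\theta_S$ on all the legs. This linear part preserves the form, so the two contributions of each edge cancel.

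A connected graph of rank $r$, other than a point, with $s$ internal vertices and hairs $\beta_1,\dots,\beta_h$, has $r-1+s+h$ edges and degree
\begin{equation}\label{degree}
(2n-2)(r-1)+s+\sum_i|\beta_i| .
\end{equation}
Hence $\cG(\fb)$ is of finite type. Filtering by the number of edges shows that $\cG$ takes quasi-isomorphisms to quasi-isomorphisms, so $H(\cG(B))$ does not depend on the model.

\section{Modeling the classifying space}\label{model}

From now on $\fb$ is the minimal Lie model of $B$ and $\varphi\colon L\to\fb$ is a model of $f$, extended to $L_+$ by $\varphi(u)=0$. We regard $K$ as a subspace of $V_{n-1}$, with orthogonal complement $K^\perp\subset V_{n-1}$. Choose a complement $H$ of $K\cap K^\perp$ in $K$. It is non-degenerate and its Witt index is the genus of $f$. Write $V=V'\oplus H$ orthogonally, and let $G$ be the isometry group of $H$.

\begin{lemma}\label{splitting}
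The models can be chosen so that $dH=0$, $dV'\subset\lib(V')$ and $\varphi(H)=0$. In particular, $G$ acts on $L_+$ and fixes $\varphi$.
\end{lemma}

\begin{proof}
By the relative Hurewicz theorem, $K$ is the Hurewicz image of $\ker\pi_n(f)\otimes\Q$. So there is a linear map $w\colon H\to\lib^{\ge2}(V_{<n-1})$ such that $a+w(a)$ is a cycle which $\varphi$ takes to a boundary. Let $\theta$ be the derivation given by trees with exactly one leaf in $H$ for which $\theta|_H=w$. It has degree $0$, increases bracket length, and vanishes on $V_{<n-1}$, $\omega_V$ and $\gamma$. Thus $e^\theta(a)=a+w(a)$.

After conjugating by $e^\theta$ we have $dH=0$, and $\varphi(H)$ consists of boundaries. As $d\omega_V=0$, the restriction of $d$ to $\lib(V)$ is $\theta_{S_0}$ for some $S_0\in\cT(V)$, and $dH=0$ says that $S_0\in\cT(V')$. Finally, $(\lib(H),0)\to L$ is a cofibration on which $\varphi$ is null-homotopic, so $\varphi$ is homotopic to a morphism which vanishes on $H$.
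\end{proof}

Let $\sP$ be the group of graded isometries of $V$ which are the identity on $K^\perp$ and on $V_j$ for $j\ne n-1$. We let it fix $H_0(M)$ and $H_{2n}(M)$. If an isometry $h$ satisfies $f_*h=f_*$, then $h-1$ vanishes on $V_{<n-1}$ and maps $V_{n-1}$ into $K$. By duality, $h\in\sP$. In the same way, an infinitesimal isometry $\theta$ of degree $0$ with $f_*\theta=0$ lies in the Lie algebra of $\sP$. The action on $K/(K\cap K^\perp)\cong H$ gives
$$
\sP=\sN\rtimes G .
$$
The kernel $\sN$ is unipotent, as it acts trivially on the quotients of $0\subset K\cap K^\perp\subset K\subset V_{n-1}$. From now on $\fu$ and $\cU$ refer to this group $\sN$.

Consider the structures on $U$ of the form
\begin{equation}\label{special}
\theta_S=d_++\theta,\quad\theta\in R\otimes\fa,\qquad\Phi=\varphi+\bar\Phi\ \text{ on $U$},\qquad\tau=\Phi(\gamma).
\end{equation}
The equation for $\tau$ follows from that for $\Phi$, because $\theta_S(\gamma)=\omega_U$. There is a universal structure of this form, over the free graded commutative algebra $A$ on the coordinates of $\theta$ and $\bar\Phi$. Since $\theta=0$, $\bar\Phi=0$ is a solution, $A$ is the cochain algebra of an $L_\infty$-algebra
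$$
\fl=\fa\oplus s^{-1}\Hom(U,\fb).
$$
As a complex, $\fl$ is the homotopy fiber of the map $\theta\mapsto\varphi\theta$ from $\fa$ to the $\varphi$-derivations $L_+\to\fb$.

The subalgebra $\fu\oplus s^{-1}\Hom(U,\fb)$ is degreewise nilpotent. Indeed, an iterated bracket with $j$ arguments in the second summand takes values in brackets of length at least $j$ in $\fb$. So, in a given degree, $j$ is bounded, and then so is the total degree of the arguments in $\fu$. Moreover, $\fu_0$ acts nilpotently in each degree. Let $\mathfrak g$ be the component of this subalgebra at $0$, and let $C$ be its cochain algebra. It is a quotient of $A$, and $G$ acts on both.

\begin{proposition}\label{comparison}
The image $\Gamma_f$ of $\pi_1\cM(f)\to G(\Q)$ is an arithmetic subgroup. There is a map $\cM(f)\to\langle\mathfrak g\rangle\hq G(\Q)$ over $BG(\Q)$. If $\cM'$ is the cover of $\cM(f)$ with group $\Gamma_f$, the induced map $\cM'\to\langle\mathfrak g\rangle$ is an isomorphism on rational cohomology.
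\end{proposition}

\begin{proof}
We first identify the target. A $p$-simplex of $X=\langle\fu\oplus s^{-1}\Hom(U,\fb)\rangle$ is a structure (\ref{special}) over $\Omega_p$ with $\theta\in\Omega_p\otimes\fu$. The contractible simplicial group $\mathcal E=\exp(\Omega_\bullet\otimes\fu)_0$ acts on $X$, by conjugating the differential and composing with $\Phi$. Since $\fu_{-1}=0$, every flat connection $\theta$ on a simplex is gauge trivial. So $\mathcal E$ is transitive on $\langle\fu\rangle$, and the stabilizer of $0$ is $\cU$. Therefore
$$
X=\mathcal E\times_\cU F_\bullet\simeq F_\bullet\hq\cU,
$$
compatibly with $G(\Q)$. Theorem \ref{known} and Lemma \ref{cyclic} now give
$$
X\hq G(\Q)\simeq F_\bullet\hq(\cU\rtimes G(\Q))\simeq\map(M_\Q,B_\Q)\hq\aut_\sP(M_\Q).
$$
As $G(\Q)$ fixes $\varphi$, the component of $\varphi$ is $\langle\mathfrak g\rangle\hq G(\Q)$. The stabilizer of $[f]$ in $\pi_0\aut^+(M)$ acts on homology through $\sP$. Hence $\cM(f)$ is also the component of $f$ in $\map(M,B)\hq\aut_\sP(M)$, and rationalization defines the required map. The cover $\cM'$ is the component of $f$ in $\map(M,B)\hq\aut_\sN(M)$.

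We use two classical facts. First, $\pi_0\aut(M_\Q)$ is the group of rational points of a linear algebraic group, a quotient of the automorphism group of $L$, and $\pi_0\aut(M)$ maps with finite kernel onto an arithmetic subgroup of it \cite{sul,wil}. Second, $[M,B]\to[M_\Q,B_\Q]$ is finite-to-one, and each component of $\map(M,B)$ is nilpotent of finite type and is rationalized by the corresponding component of $\map(M_\Q,B_\Q)$ \cite{hmr}.

By the first fact, the preimage of $G(\Q)\subset\pi_0\aut(M_\Q)$ in $\pi_0\aut(M)$ maps onto an arithmetic subgroup of $G$. This preimage permutes the finitely many classes over $[f_\Q]$, so a subgroup of finite index fixes $[f]$. Thus $\Gamma_f$ contains an arithmetic subgroup. As it preserves a lattice in $H$, it is arithmetic.

Now compare the homotopy exact sequences of $\cM'\to B\aut_\sN(M)$ and of $\langle\mathfrak g\rangle\to B\aut_\sN(M_\Q)$. They show that $\cM'\to\langle\mathfrak g\rangle$ is a rational isomorphism on $\pi_j$ for $j\ge2$. Each fundamental group is an extension of the stabilizer of $[f]$, respectively $[f_\Q]$, by the cokernel of $\pi_1\aut\to\pi_1\map$. On these cokernels the map is the rationalization of a finitely generated nilpotent group. The group $\pi_0\aut_\sN(M_\Q)$ is unipotent. Hence the map of stabilizers has finite kernel and finitely generated image. Also, each element of its target has a power coming from $\pi_0\aut(M)$, and a further power of the lift fixes $[f]$.

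It follows that $\pi_1\cM'$ maps with finite kernel onto a finitely generated nilpotent group whose Malcev completion is $\pi_1\langle\mathfrak g\rangle$. The two fundamental groups therefore have the same cohomology with coefficients in any finite dimensional unipotent rational representation of $\pi_1\langle\mathfrak g\rangle$. The rational cohomology groups of the universal covers agree and are such representations. The Serre spectral sequence finishes the proof.
\end{proof}

\section{The invariants of the model}\label{invariants}

The structure (\ref{special}) over $C$ gives a chain map $Z\colon\cG(\fb)\to C^G$. Choose a space of cocycles $\mathcal H\subset\cG(\fb)$, graded by degree and rank, which represents $H^{>0}(\cG(\fb))$. The purpose of this section is to prove:

\begin{theorem}\label{algebraic}
If $f$ has genus $g$, the morphism $Z\colon(\Lambda\mathcal H,0)\to C^G$ induces an isomorphism on cohomology in degrees $<g$.
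\end{theorem}

We begin by describing $A^G$ and $C^G$ in terms of graphs. Put $Y=V'\oplus\Q\gamma$, so that $U=\Q u\oplus Y\oplus H$. In (\ref{special}) we have
\begin{equation}\label{constants}
S=S_1+S_0+\bar S,\qquad\Phi=\varphi+\bar\Phi,
\end{equation}
where $\bar S\in A\otimes\cT(Y\oplus H)$ and $\bar\Phi\in A\otimes U\otimes\fb$ are the {\em variable} tensors. The others are {\em constant}. By Lemma \ref{splitting}, all legs of $S_0$ lie in $V'$, and the leg of $\varphi$ lies in $V'\oplus\Q u$. The tensor $S_1$ accounts for the terms $\omega_V$ and $[u,-]$ of $d_+$. It is a combination of the tripods with legs $(u,\omega_{V'})$, $(u,\omega_H)$ and $(u,u,\gamma)$.

The generators of $A$ are therefore represented by vertices of three kinds: internal vertices, each of whose legs is either an {\em $H$-leg} or carries a {\em label} in $Y^\sharp$; hairs, whose leg is either an $H$-leg or is labeled; and points, which represent the $u$-component $\bar\Phi(\gamma)$ of $\bar\Phi$. A {\em diagram} is a finite set of such vertices with a perfect matching of their $H$-legs. Let $\cD$ be the span of all diagrams. It is the free graded commutative algebra on the span $Q$ of the connected ones, and it maps onto $A^G$ by (IT). The degree of a connected diagram other than a point is given by (\ref{degree}), plus the degrees in $Y$ of the labels. These are positive, so $Q$ is of finite type, and all the filtrations below are finite in each degree.

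The differential of $A$ lifts to $\cD$, with terms of two kinds.
\begin{itemize}
\item[(I)] A vertex is expanded, each new tensor is decomposed as in (\ref{constants}), and each new edge is decomposed according to the summands of $U$. After the constant tensors are evaluated, the vertex has been replaced by a forest of variable vertices, among which its $H$-legs are distributed.
\item[(II)] The only exception comes from the summand $\omega_H$ of $d\gamma$ in the differential of $\fa$. Two $H$-legs of an internal vertex are replaced by the label $\gamma^\sharp$, and the edges which ended there are fused. If this produces a circle, the circle is replaced by $\pm\dim H$.
\end{itemize}
Decomposing all vertices and edges in the same manner lifts $Z$ to a map $\cG(\fb)\to\cD$.

Next we describe the quotient $C$. The space $E$ of generators of $A$, which is dual to $s\fl$, is the sum of its parts $E^{(m)}$ with $m$ $H$-legs. For $m\ge2$, an element of $E^{(m)}$ has degree
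\begin{equation}\label{legs}
(m-2)(n-1)+1+\text{(sum of the degrees of the labels)} .
\end{equation}
This is at least $2$, except for the internal vertex with two $H$-legs and no labels. We call that vertex {\em bare}. It is dual to the Lie algebra of $G$.

Let $(\theta,\sigma)$ be a $0$-cycle of $\fl$. Then $\varphi\theta$ is the boundary of a $\varphi$-derivation, and so takes decomposable values. Hence the linear part of $\theta$ is annihilated by $f_*$ and lies in the Lie algebra of $\sP$. It lies in that of $\sN$ precisely when its component $H\to H$ vanishes. Write $\delta$ for the linear part of the terms (I); it preserves each $E^{(m)}$. By (\ref{legs}), the terms (II) vanish on generators of degree $\le0$. We conclude that $C=\Lambda\bar E$, where
\begin{equation}\label{truncation}
\bar E^{(m)}=\begin{cases}E^{(m)}\big/\bigl((E^{(m)})^{\le0}+\delta(E^{(m)})^0\bigr)&\text{if $m=0,1$},\\ E^{(2)}/(\text{bare vertex})&\text{if $m=2$},\\ E^{(m)}&\text{if $m\ge3$.}\end{cases}
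\end{equation}
Let $\bar\cD=\Lambda\bar Q$ be the corresponding quotient of $\cD$.

The algebras $A$ and $C$ are defined for a form space $H$ of any dimension, the other data being fixed, and all the above formulas are polynomial in $\dim H$. So identities between diagrams can be checked, by (IT), for large $H$. In particular, $\cD\to\bar\cD$ is a morphism of augmented cdga's and $Z\colon\cG(\fb)\to\cD$ is a chain map.

We regard $Q$ and $\bar Q$ as the complexes of indecomposables, in which disconnected terms are dropped, and we filter them by rank. A term (II) removes an edge and keeps all the vertices, so it is disconnected or of smaller rank. The same holds for a term (I) whose forest is not a tree. Thus the differential of $\gr Q$ consists of the terms (I) which replace a vertex by a tree. The map $Z\colon\cG(\fb)\to Q$ is filtered, because the terms of $Z(\Xi)$ are obtained from $\Xi$ by cutting edges and by erasing or smoothing vertices.

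The diagrams with a bare vertex span a subcomplex of $\gr Q$, since the only tree which replaces a bare vertex consists of two bare vertices. Let $Q'$ be the quotient. We get chain maps
$$
\cG(\fb)\stackrel{Z}{\longrightarrow}Q'\longrightarrow\gr\bar Q .
$$
The connectivity of $f$ controls the second one.

\begin{lemma}\label{untruncate}
The map $Q'\to\gr\bar Q$ is an isomorphism on cohomology in positive degrees.
\end{lemma}

\begin{proof}
Let $L'=\lib(Y)$ be the quotient of $L$ by the ideal generated by $H$. A tree with exactly one leaf in $H$ can be rooted at that leaf. So the part of $\fl$ with one $H$-leg, with the differential dual to $\delta$, is
$$
\Hom(H,\ L'\oplus s^{-1}\fb),
$$
where $L'\oplus s^{-1}\fb$ is the homotopy fiber of $\varphi\colon L'\to\fb$. On generators this morphism is bijective in degrees $<n-1$ and surjective in degree $n-1$, because $f$ is $n$-connected and $H\subset K$. The same is then true of $\varphi$ itself and of $H_*(\varphi)$. Hence the homotopy fiber has no homology in degrees $<n-1$. As $H$ lies in degree $n-1$, the complex $(E^{(1)},\delta)$ has no cohomology in degrees $\le0$, and $E^{(1)}\to\bar E^{(1)}$ is a quasi-isomorphism.

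Filter the kernel of $Q'\to\gr\bar Q$ by the number of vertices. The associated graded differential is $\delta$, acting on the decorations. Tensor products and coinvariants of finite groups are exact. By (\ref{truncation}) and the previous paragraph, the summand of each graph with at least one edge is acyclic. What remains is the kernel of $E^{(0)}\to\bar E^{(0)}$, whose cohomology lies in degrees $\le0$. The long exact sequence gives the result.
\end{proof}

\begin{lemma}\label{cancel}
The map $Z\colon\cG(\fb)\to Q'$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
Let $J\subset Q'$ be spanned by the diagrams with at least one label. It is a subcomplex: an expansion can absorb labels into a constant tensor, but the contraction of that tensor with a variable vertex leaves a new label there. The quotient $Q'/J$ is spanned by the connected graphs with no labels and no bivalent vertices, and its differential is the sum of the expansions. That is, $Q'/J=\cG(\fb)$.

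We claim that the composite $\cG(\fb)\to Q'\to Q'/J$ is the identity. This is clear on points. For any other graph $\Xi$, consider a non-constant term of $Z(\Xi)$ without labels. In it, a leg $\gamma$ can only occur at a constant vertex $(u,u,\gamma)$. But edges match legs $u$ with legs $\gamma$, so these are equal in number, and therefore neither occurs. The constant vertices then have all their legs in $V'$, and the variable vertices have all their legs in $H$. Since $\Xi$ is connected, all vertices are variable, and the term is $\Xi$ itself.

It remains to prove that $J$ is acyclic. Grade $\fb^\sharp$ by bracket length. To a diagram associate the pair
$$
(\text{total length of its decorations in $\fb^\sharp$},\ \text{number of labels}),
$$
ordered lexicographically. The terms of the differential which involve $d_\fb^\sharp$, or a constant tensor $\varphi$, lower the first entry; here we use that $\fb$ is minimal. The other terms involving a constant tensor are dual to applying the differential of $L'$ to a leaf. They replace at least two labels by one, and so lower the second entry. On the associated graded complex we are left with the expansions in which all tensors are variable and all new edges are in $H$.

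Call an internal vertex a {\em cap} if it has two legs, one labeled and one an $H$-leg. Let $c$ be the number of edges which meet a cap. Each remaining expansion either preserves $c$ or increases it by one. Filter again, by the degree minus $c$. The associated graded differential consists of the expansions which move a label onto a new cap.

A cap is joined to an internal vertex with at least three legs, to a hair, or to another cap. Accordingly, this last complex is the sum of the following three.
\begin{itemize}
\item The diagrams having an internal vertex with at least three legs. Fix the diagram obtained by absorbing all the caps. Each label is either attached directly or lies on a cap, and passing from the first position to the second is an isomorphism. So we get the coinvariants, under a finite group, of a tensor product which has one acyclic two term factor for each label. There is at least one label, so the complex is acyclic.
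\item A labeled hair, which maps isomorphically to a hair joined to a cap.
\item A bivalent vertex with two labels, which maps isomorphically to two caps joined by an edge.
\end{itemize}
All three are acyclic, and hence so is $J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{algebraic}]
The complex $\bar Q$ lies in positive degrees. By Lemmas \ref{untruncate} and \ref{cancel}, the filtered map $\mathcal H\to\bar Q$ is a quasi-isomorphism on associated graded complexes, and so it is a quasi-isomorphism. The word length filtrations of $\Lambda\mathcal H$ and $\bar\cD=\Lambda\bar Q$ are finite in each degree. Hence $\Lambda\mathcal H\to\bar\cD$ is a quasi-isomorphism too.

By (\ref{legs}) and (\ref{truncation}), a generator of $C$ with $m$ $H$-legs has degree at least $m/2$. So a diagram of degree $q$ in $\bar\cD$ has at most $q$ edges. As $\dim H\ge2g$, (IT) shows that $\bar\cD\to C^G$ is bijective in degrees $\le g$.
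\end{proof}

\section{The stable cohomology}\label{proof}

The last ingredient is the stable cohomology of arithmetic groups, see \cite[Theorem 7.5 and \S\S9--11]{bo1} and \cite[Theorem 4.4]{bo2}.

\begin{theorem}[Borel]\label{borel}
For every $k$ there is an integer $g_1(k)$ with the following property. Suppose that $H$ has Witt index at least $g_1(k)$, and let $\Gamma\subset G(\Q)$ be arithmetic. Then, in degrees $\le k$, the algebra $H^*(\Gamma;\Q)$ is isomorphic to $\cB_n$, and
$$
H^*(\Gamma;\Q)\otimes W^G\longrightarrow H^*(\Gamma;W)
$$
is an isomorphism for every subquotient $W$ of a finite sum of representations $H^{\otimes m}$ with $m\le2k$.
\end{theorem}

The bound does not depend on the anisotropic part of $H$. Borel's ranges are controlled by the real rank, and by comparing the half sum of the positive rational roots with sums of roots and weights. For Witt index $g$ the real rank is at least $g$. In the basis of simple roots the half sum has coordinates at least $(g-1)/2$, while the roots and the weights of $H$ have coordinates at most $2$. Note also that the orthogonal and special orthogonal groups have the same invariants in $H^{\otimes m}$ for $m<\dim H$.

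\begin{proof}[Proof of Theorem \ref{main}]
Put $g_0(k)=\max\{g_1(k),k+1\}$. By Proposition \ref{comparison}, the Serre spectral sequence of $\cM'\to\cM(f)\to B\Gamma_f$ has
$$
E_2^{p,q}=H^p(\Gamma_f;H^q(C)).
$$
We saw at the end of \S\ref{invariants} that the monomials in $C^q$ have at most $2q$ $H$-legs. So Theorems \ref{borel} and \ref{algebraic} give, for $p,q\le k$,
$$
E_2^{p,q}=H^p(\Gamma_f;\Q)\otimes H^q(C)^G=\cB_n^p\otimes(\Lambda\mathcal H)^q .
$$
Here $H(C)^G=H(C^G)$ because $G$ is reductive.

A cocycle of $C^G$ is a $G(\Q)$-invariant polynomial form on $\langle\mathfrak g\rangle$. It defines a form on $\langle\mathfrak g\rangle\hq G(\Q)$, and hence a class in $H^*(\cM(f);\Q)$. This gives a morphism of algebras $\Lambda\mathcal H\to H^*(\cM(f);\Q)$, whose restriction to $\cM'$ is the one in Theorem \ref{algebraic}. Multiplying by the classes pulled back from $B\Gamma_f$, we obtain
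$$
\cB_n\otimes\Lambda\mathcal H\longrightarrow H^*(\cM(f);\Q),
$$
where the generators of $\cB_n$ of degree $>k$ may be sent to zero. In total degree $\le k$, every element of $E_2$ is thus a permanent cycle, and so $E_2=E_\infty$ there. The morphism is an isomorphism on associated graded spaces in those degrees, and the theorem follows.
\end{proof}

\section{Consequences and examples}\label{apli}

\begin{proof}[Proof of Proposition \ref{generators}]
For (ii), take $\fb$ abelian with zero differential, so that $(s\fb)^\sharp=\pi$. The differential of $\cG(\fb)$ then only splits internal vertices. The points and the graphs formed by two hairs give the summands $(r,h)=(0,1)$ and $(0,2)$. The other graphs form the dual of the hairy Lie graph complex. By \cite{ko1,cv} for $h=0$ and \cite{ckv,chkv} in general, the cohomology of its part of rank $r$ with $h$ hairs, in the position of $s$ internal vertices, is
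$$
H_{2r-2+h-s}(\Gamma_{r,h};\Q)\otimes_{\Sigma_h}\bigl((s\fb)^\sharp\bigr)^{\otimes h}.
$$
The degrees are given by (\ref{degree}).

For (i), let $\fb$ be arbitrary. For $r=0$ the above says that, with respect to the splitting of vertices, the trees with $h$ hairs have cohomology $\Lambda^h(s\fb)^\sharp$. The isomorphism sends a trivalent tree to the product of its hairs, and the other trees to zero. Expanding a hair of a trivalent tree gives a trivalent tree only through $d_\fb^\sharp$ or the dual of the bracket. The same holds for a point and for two hairs joined by an edge. So, after rescaling by non-zero factors depending on $h$, we get a chain map of degree $2n$ from $\cG_0(\fb)$ to the reduced Chevalley--Eilenberg cochains of $\fb$. Filtering by $h$ shows that it is a quasi-isomorphism. The target computes $\widetilde H^*(B;\Q)$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{postnikov} and \ref{highly}]
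The Postnikov section $f\colon M\to B$ is $n$-connected, and composition with it is a weak equivalence $\map(B,B)\to\map(M,B)$. Hence $\cM(f)$ is the component of the identity in $\aut(B)\hq\aut^+(M)$. This is the homotopy fiber of $B\aut^+(M)\to B\aut_I(B)$. Since $\pi_n(B)=0$, each summand $S^n\times S^n$ contributes a hyperbolic plane to $K$. Now apply Theorem \ref{main}.

If $M$ is $(n-1)$-connected, then $B$ is contractible and $\cM(f)=B\aut^+(M)$. Only the summands with $h=0$ remain in Proposition \ref{generators}(ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{complete}]
By the Lefschetz theorem, the hyperplane class $x$ is an $n$-connected map $f\colon M\to K(\Z,2)$. As $n$ is odd, its genus is $b_n(M)/2$. Also $x^n\ne0$, so an orientation preserving self equivalence cannot send $x$ to $-x$. We get a fibration sequence
$$
K(\Z,2)\longrightarrow\cM(f)\longrightarrow B\aut^+(M).
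$$
The class $x$ extends to the total space of the universal fibration over $\cM(f)$. Let $\kappa\in H^2(\cM(f);\Q)$ be the fiber integral of its $(n+1)$st power. If $t$ generates $H^2(K(\Z,2))$, then $\kappa$ restricts to
$$
\int_M(x+t)^{n+1}=(n+1)\Bigl(\int_Mx^n\Bigr)\,t\ne0 .
$$
By the Leray--Hirsch theorem, $H^*(B\aut^+(M);\Q)\cong H^*(\cM(f);\Q)/(\kappa)$.

Theorem \ref{main} and Proposition \ref{generators}(ii) describe $H^*(\cM(f);\Q)$ in degrees $\le k$. It is free on the generators in the statement and on one more, of degree $2$, which comes from $(r,h)=(0,n+1)$. There are no generators of degree $1$: those with $r=0$ have even degree, and the others have degree at least $2$ by (\ref{degree}). Hence $\kappa$ is indecomposable, and dividing by it removes exactly one generator of degree $2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ber1} A. Berglund, Rational homotopy theory of mapping spaces via Lie theory for $L_\infty$-algebras, {\em Homology Homotopy Appl.} 17 (2015).

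\bibitem{ber2} A. Berglund, Rational models for automorphisms of fiber bundles, {\em Doc. Math.} 25 (2020).

\bibitem{ber3} A. Berglund, Poincar\'e duality fibrations and graph complexes, preprint.

\bibitem{bm} A. Berglund and I. Madsen, Rational homotopy theory of automorphisms of manifolds, {\em Acta Math.} 224 (2020), 67--185.

\bibitem{bs} A. Berglund and R. Stoll, Equivariant algebraic models for relative self-equivalences and block diffeomorphisms, preprint (2025).

\bibitem{bz} A. Berglund and T. Zeman, Algebraic models for classifying spaces of fibrations, {\em Geom. Topol.} 29 (2025), 3567--3634.

\bibitem{bo1} A. Borel, Stable real cohomology of arithmetic groups, {\em Ann. Sci. \'Ecole Norm. Sup.} 7 (1974).

\bibitem{bo2} A. Borel, Stable real cohomology of arithmetic groups II, in {\em Manifolds and Lie groups}, Progr. Math. 14, Birkh\"auser, 1981.

\bibitem{bfmt} U. Buijs, Y. F\'elix, A. Murillo and D. Tanr\'e, {\em Lie models in topology}, Progr. Math. 335, Birkh\"auser, 2020.

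\bibitem{chkv} J. Conant, A. Hatcher, M. Kassabov and K. Vogtmann, Assembling homology classes in automorphism groups of free groups, {\em Comment. Math. Helv.} 91 (2016).

\bibitem{ckv} J. Conant, M. Kassabov and K. Vogtmann, Hairy graphs and the unstable homology of $\mathrm{Mod}(g,s)$, $\Out(F_n)$ and $\mathrm{Aut}(F_n)$, {\em J. Topol.} 6 (2013).

\bibitem{cv} J. Conant and K. Vogtmann, On a theorem of Kontsevich, {\em Algebr. Geom. Topol.} 3 (2003).

\bibitem{fnw} M. Felder, F. Naef and T. Willwacher, Stable cohomology of graph complexes, {\em Selecta Math.} 29 (2023).

\bibitem{ffm} Y. F\'elix, M. Fuentes and A. Murillo, Lie models of homotopy automorphism monoids and classifying fibrations, arXiv:2103.06543.

\bibitem{grw1} S. Galatius and O. Randal-Williams, Stable moduli spaces of high-dimensional manifolds, {\em Acta Math.} 212 (2014).

\bibitem{grw2} S. Galatius and O. Randal-Williams, Homological stability for moduli spaces of high dimensional manifolds II, {\em Ann. of Math.} 186 (2017).

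\bibitem{grey} M. Grey, On rational homological stability for block automorphisms of connected sums of products of spheres, {\em Algebr. Geom. Topol.} 19 (2019).

\bibitem{hl} A. Hamilton and A. Lazarev, Symplectic $C_\infty$-algebras, {\em Mosc. Math. J.} 8 (2008).

\bibitem{hmr} P. Hilton, G. Mislin and J. Roitberg, {\em Localization of nilpotent groups and spaces}, North-Holland, 1975.

\bibitem{ko1} M. Kontsevich, Formal (non)commutative symplectic geometry, in {\em The Gelfand Mathematical Seminars 1990--1992}, Birkh\"auser, 1993.

\bibitem{ko2} M. Kontsevich, Feynman diagrams and low-dimensional topology, in {\em First European Congress of Mathematics II}, Birkh\"auser, 1994.

\bibitem{mw} I. Madsen and M. Weiss, The stable moduli space of Riemann surfaces: Mumford's conjecture, {\em Ann. of Math.} 165 (2007).

\bibitem{may} J. P. May, Classifying spaces and fibrations, {\em Mem. Amer. Math. Soc.} 155 (1975).

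\bibitem{sta} J. Stasheff, A classification theorem for fibre spaces, {\em Topology} 2 (1963).

\bibitem{sta2} J. Stasheff, Rational Poincar\'e duality spaces, {\em Illinois J. Math.} 27 (1983).

\bibitem{stoll} R. Stoll, The stable cohomology of self-equivalences of connected sums of products of spheres, {\em Forum Math. Sigma} 12 (2024).

\bibitem{sul} D. Sullivan, Infinitesimal computations in topology, {\em Publ. Math. IH\'ES} 47 (1977).

\bibitem{tan} D. Tanr\'e, {\em Homotopie rationnelle: mod\`eles de Chen, Quillen, Sullivan}, Lecture Notes in Math. 1025, Springer, 1983.

\bibitem{weyl} H. Weyl, {\em The classical groups}, Princeton University Press, 1939.

\bibitem{wil} C. Wilkerson, Applications of minimal simplicial groups, {\em Topology} 15 (1976).

\end{thebibliography}

\end{document}
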